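\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\m}{\mathsf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ahat}{\hat{\mathcal A}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\tr}{tr}

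\title{On the stable cohomology of moduli spaces of non-negatively Ricci curved six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_g$ be the connected sum of $g$ copies of $S^3\times S^3$. In a range of degrees growing with $g$, the rational cohomology of the observer moduli space of all metrics on $W_g$ is a polynomial algebra of tautological classes. We determine, for large $g$, exactly which of these classes vanish on the moduli space of metrics with positive, or with non-negative, Ricci curvature. They form the ideal generated by the components of the Dirac index. As a consequence, the full moduli spaces of such metrics on $W_g$ have non-trivial rational cohomology in all degrees divisible by four, in a range tending to infinity with $g$. The proof combines a gluing of Taub--NUT metrics along arbitrary surfaces with a vanishing theorem for modular symbols of rank three.
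\end{abstract}

\section{Introduction}

The moduli space of metrics satisfying a curvature condition lies inside the moduli space of all metrics. A basic way to measure the strength of the condition is to ask how much of the topology of the larger space is present in the smaller one. In terms of fibre bundles, one asks which characteristic classes must vanish when the fibres satisfy the condition.

For lower Ricci curvature bounds, earlier work gives examples of non-trivial classes. Tuschmann and Wiemeler \cite{TW} found the first higher rational cohomology classes of moduli spaces of non-negative Ricci curvature. Their classes come from flat tori through the splitting theorem, and they asked for simply connected examples. Degen \cite{Degen} treated the K3 surface, on which all such metrics are Ricci flat. Botvinnik, Walsh and Wraith \cite{BWW} and Hertl \cite{Hertl} detected homotopy groups of observer moduli spaces of spheres and complex projective spaces. The index of the Dirac operator, which underlies the results of \cite{BERW} on scalar curvature, was applied to spaces of Ricci positive metrics in \cite{BEW,FR,KKRW}. Related questions about bordism classes of single manifolds, or of total spaces, are studied in \cite{HH,Li}.

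Here we answer the question completely in the stable range for the manifolds
\[W_g=\#^g\,S^3\times S^3,\]
which admit positive Ricci curvature by Sha and Yang \cite{SY}. Cohomology has rational coefficients unless stated otherwise.

Let $\M^{o}(W_g)$ be the observer moduli space of all metrics, that is, the quotient by the diffeomorphisms which fix a point and its tangent space. Every $c\in H^n(BSO(6))$ defines a tautological class $\kappa_c\in H^{n-6}(\M^o(W_g))$. Galatius and Randal-Williams \cite{GRW1,GRW2} proved the analogue of the Madsen--Weiss theorem: in degrees at most $(g-3)/2$,
\begin{equation}\label{eq:GRW}
H^*(\M^o(W_g))=\Q[\,\kappa_c\;;\;c\text{ a monomial in }p_1,p_2,e\text{ of degree}>6\,].
\end{equation}
Denote by $\Ahat_j\in H^{4j}(BSO(6))$ the components of the $\hat A$-class.

\begin{theorem}\label{thm:main}
For every $k$ there is a $g_0$ such that for $g\geq g_0$ the kernel of the restriction
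\[H^*(\M^o(W_g))\longrightarrow H^*(\M^o_{\Ric>0}(W_g))\]
agrees in degrees at most $k$ with the ideal generated by the classes $\kappa_{\Ahat_j}$, $j\geq2$. The same holds for each of the conditions $\Ric\geq0$, $\scal>0$ and $\scal\geq0$.
\end{theorem}

Thus one polynomial generator of \eqref{eq:GRW} is lost in each of the degrees $2,6,10,\dots$, and the others stay algebraically independent. Dually, we obtain:

\begin{cor}\label{cor:dual}
For $g\geq g_0$, a rational homology class of $\M^o(W_g)$ of degree at most $k$ can be represented by metrics of positive Ricci curvature as soon as it can be represented by metrics of non-negative scalar curvature.
\end{cor}

Some of these classes descend to the quotient $\M$ by the full diffeomorphism group, which is the moduli space considered in \cite{TW}. Let $\Gamma_g\subset GL_{2g}(\Z)$ be the group preserving the standard symplectic form up to sign.

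\begin{theorem}\label{thm:full}
Let $M$ be $W_g$ or $W_g\times S^m$ with $m\geq2$. If $g$ is large compared with $k$, then $H^*(\Gamma_g)$ injects into $H^*(\M_{\Ric\geq0}(M))$ and into $H^*(\M_{\Ric>0}(M))$ in degrees at most $k$. In particular, for $4i\leq k$ the Betti number $b_{4i}$ of these spaces is at least the number of partitions of $2i$ into odd parts.
\end{theorem}

The manifolds in this theorem are simply connected, and their dimension stays fixed while the degree grows.

\begin{remark}
We do not claim that all cohomology of $\M^o_{\Ric>0}(W_g)$ is tautological, and we give no bound for $g_0$. The proof is specific to dimension six. We leave open the corresponding problem for $\#^gS^n\times S^n$, $n>3$.
\end{remark}

The proof of Theorem~\ref{thm:main} has three parts. First, every oriented surface of genus $g$ in $S^5$ is the fixed set of a circle action on $W_g$ with orbit space $S^5$. We collapse the circle and insert Taub--NUT metrics along the surface. This gives positive Ricci curvature for arbitrary families of surfaces. The estimates are sharp enough to form connected sums in which different summands use different circles.

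Second, the theorem of Cantero and Randal-Williams \cite{CRW} on embedded surfaces supplies enough families to make the ideal of relations invariant under certain derivations. This reduces the problem to a linear functional equation for polynomials in three variables.

Third, we show that the $\hat A$-class is the only solution of this equation. This step is arithmetic. It uses the non-vanishing of $L$-values of cusp forms and a vanishing theorem for the cohomology of subgroups of $SL_3(\Z)$.

Several ingredients come from elsewhere. The local model is the Gibbons--Hawking ansatz \cite{GH}. Spreading out positive Ricci curvature by conformal changes goes back to Aubin and Ehrlich \cite{Ehrlich}. Lemma~\ref{lem:neck} is a version of constructions in \cite{CN,BNS}. Torus actions were used to detect tautological classes in \cite{Ebert,RW}. Our functional equation is an integrated form of invariance under flops, whose relation to elliptic genera was found by Totaro \cite{Totaro}.

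Section~\ref{sec:prelim} introduces the bundles and computes their tautological classes. Section~\ref{sec:metrics} constructs the metrics, and Section~\ref{sec:symbols} solves the functional equation. The theorems above are proved in Section~\ref{sec:cohom}.

\section{Moduli spaces, tautological classes and circle actions}\label{sec:prelim}

\subsection{Moduli spaces and tautological classes}

For a smooth oriented bundle $E\to B$ of closed six-manifolds, $\kappa_c(E)$ is the fibre integral of the class $c$ of the vertical tangent bundle. We write $c=c(x,y,z)$ in terms of Chern roots. Then $e=xyz$, and the $p_i$ are the elementary symmetric functions of $x^2,y^2,z^2$.

The space $\M^o(W_g)$ classifies $W_g$-bundles with a trivialised disc subbundle. A fibrewise metric on such a bundle defines a classifying map to $\M^o(W_g)$, with image in the subspace given by its curvature condition; see \cite[Section 1]{BWW}. The following lemma is standard.

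\begin{lemma}\label{lem:lich}
The classes $\kappa_{\Ahat_j}$ vanish on $\M^o_{\scal\geq0}(W_g)$.
\end{lemma}
\begin{proof}
The fibres are $2$-connected and the vertical tangent bundle is trivial along a section, so it is spin. If $\scal\geq0$, a harmonic spinor is parallel. A non-zero parallel spinor would make the six-manifold K\"ahler, which is impossible as $b_2=0$. So the Dirac operators are invertible, and the claim follows from the family index theorem.
\end{proof}

\subsection{Blocks and chains}

Let $T=U(1)^3$ act on $\C\times\C^2$, with coordinates $(z,q)$. Let $x\colon\C^2\to\R^3$ be the Hopf map, $|x(q)|=|q|^2$. Then
\[D^6=\{|z|^2+|q|^4\leq1\}\longrightarrow D^5=\{|z|^2+|x|^2\leq1\}\]
is the quotient by the circle in $T$ which acts on $q$ by scalars. On boundaries it gives a map $S^5\to S^4$. Put
\[A=[-4,4]\times S^4,\qquad \Sigma_0=[-4,4]\times\{x=0\},\]
and let $t$ be the first coordinate. We call $[-4,4]\times S^5\to A$ the standard model.

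Let $L=(L_1,L_2,L_3)$ be Hermitian line bundles over a compact manifold $B$. For a $T$-space $Y$ we write $Y_L\to B$ for the associated bundle. Let $\Sigma\subset A_L$ be a smooth subbundle of connected oriented surfaces of genus $g$ which equals $\Sigma_0$ for $|t|\geq\frac12$. A hat will indicate that both ends have been capped off with the standard discs. Let $J=[-4,4]\times\{\ast\}\subset A$, where $\ast\in S^4$ is a fixed point of $T$.

\begin{lemma}\label{lem:block}
There is a bundle $E\to B$ with a fibrewise semi-free circle action, with orbit space $A_L$ and fixed set $\Sigma$, such that:
\begin{enumerate}
\item Near $\Sigma$ the map $E\to A_L$ is the Hopf map $N\to\nu$ from a Hermitian plane bundle $N$ to the normal bundle $\nu$ of $\Sigma$.
\item For $t\leq-1$ it is the standard model associated with $L$. For $t\geq1$ it is the standard model associated with $L'=(L_1,L_2\otimes D,L_3\otimes D)$, for a line bundle $D$ over $B$.
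\item Up to sign, $d=c_1(D)$ is the fibre integral over $J$ of the class dual to $\Sigma$.
\item The fibres of $\hat E$ are diffeomorphic to $W_g$.
\end{enumerate}
The construction is natural in $B$ up to isomorphism.
\end{lemma}
\begin{proof}
We use integral cohomology. Restriction from the $S^5$-bundle $\hat A_L$ to either cap is an isomorphism in degrees at most four. On a cap, the Thom class of $\hat\Sigma$ is the coboundary of the Chern class of the standard circle bundle. So the class dual to $\hat\Sigma$ vanishes in $H^3(\hat A_L)$. Hence the Thom class is the coboundary of a class in $H^2(\hat A_L\setminus\hat\Sigma)$, and exactly one such class is standard on the left cap. On the right cap it differs from the standard class by an element of $H^2(B)$. This gives (2), and restriction to $B\times(J,\partial J)$ gives (3).

The corresponding circle bundle is a Hopf bundle on each normal sphere of $\Sigma$. This lifts the structure group of $\nu$ to $U(2)$, and we fill in $\Sigma$ as in (1).

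In a fibre, $S^5\setminus\hat\Sigma$ is simply connected, and its $H_2\cong\Z$ is generated by a normal sphere. So the circle bundle is $2$-connected, and so is the fibre of $\hat E$. Its Euler characteristic is that of the fixed set, namely $2-2g$. Now (4) follows from Smale's classification \cite{Smale}.
\end{proof}

\begin{definition}
We call $E$ a \emph{block} with input $L$ and output $L'$. Permuting the roles of $L_1,L_2,L_3$ cyclically gives three types of blocks. A \emph{chain} is a sequence of blocks $E_1,\dots,E_r$ over $B$, of any types, such that $E_1$ has trivial input and the input of $E_{i+1}$ is the output of $E_i$. If $L$ is the last output, the \emph{bundle of the chain} is
\[(B\times D^6)\cup E_1\cup\dots\cup E_r\cup D^6_L .\]
\end{definition}

Here the different models of $S^5$ in $\C^3$ are identified by radial projection. The bundle of a chain is a $W_g$-bundle with a trivialised disc, where $g$ is the sum of the genera. By cutting and pasting, appending a block $E$ with input $L$ changes $\kappa_c$ by
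\begin{equation}\label{eq:Delta}
\Delta_c=\kappa_c(\hat E)-\kappa_c(\hat E_0),
\end{equation}
where $E_0$ is the block with input $L$ and $\Sigma=\Sigma_0$.

\subsection{Tautological classes of a block}

Write $a$, $u+b/2$, $u-b/2$ for the Chern classes of $L_1,L_2,L_3$. On $\hat\Sigma$ let $\tau$ be the vertical Euler class, and let $\ell\pm v/2$ be the Chern roots of $N$, so that $p_1(\nu)=v^2$. Define an operator on polynomials by
\[(S_vp)(\ell)=\frac1v\int_{\ell-v/2}^{\ell+v/2}p .\]
It is an invertible power series in $v^2\partial_\ell^2$. Let $q_c(\tau,v^2,\ell)$ be the quotient in the division of $c(\tau,\ell+v/2,\ell-v/2)$ by $\ell^2-v^2/4$, as polynomials in $\ell$.

\begin{lemma}\label{lem:loc}
For every block, every polynomial $p$ and every $c$ we have
\begin{gather}
\tau^2+v^2=a^2+b^2,\qquad \tau^2v^2=a^2b^2,\label{eq:whitney}\\
\int_{\hat\Sigma}(S_vp)(\ell)=0,\label{eq:stokes}\\
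\kappa_c(\hat E)=\int_{\hat\Sigma}q_c .\label{eq:loc}
\end{gather}
\end{lemma}
\begin{proof}
The vertical Pontryagin class of $\hat A_L$ is $(1+a^2)(1+b^2)$. This gives \eqref{eq:whitney}.

The bundle $\mathbb P(N)=S(\nu)$ bounds the complement of a tube around $\hat\Sigma$, and the Chern class of its tautological line bundle extends over this complement. So every polynomial in this class has fibre integral zero over $B$. Apply this to a primitive of $p$ and integrate first over the fibres of $\mathbb P(N)\to\hat\Sigma$. The result is \eqref{eq:stokes}.

Let $\xi$ be the equivariant parameter of the circle. By the localisation formula, the equivariant extension of $\kappa_c(\hat E)$ is
\[\int_{\hat\Sigma}\frac{c(\tau,\ell+\xi+v/2,\ell+\xi-v/2)}{(\ell+\xi)^2-v^2/4}.\]
It is a polynomial in $\xi$, and the remainder of the division contributes only negative powers of $\xi$. We may therefore drop the remainder and put $\xi=0$.
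\end{proof}

\section{Metrics on chains}\label{sec:metrics}

The goal of this section is the following result.

\begin{theorem}\label{thm:metric}
The bundle of every chain admits a fibrewise metric of positive Ricci curvature.
\end{theorem}

All metrics below are fibrewise. Principal curvatures refer to the outward normal, so they are positive for a Euclidean ball. We use Perelman's gluing theorem \cite{Perelman} in the family version of \cite[Section 2]{BWW}: if two bundles with $\Ric>0$ over a compact base are glued by an isometry of boundary components, and the sum of the two second fundamental forms is positive definite, then the metric can be smoothed near the seam keeping $\Ric>0$.

\subsection{Necks and collapsing five-spheres}

Let $\m$ be a $T$-invariant metric on $S^5$ and $\delta>0$. A bundle of compact manifolds with $\Ric>0$ has \emph{type} $(\m,\delta)$ if its boundary is $(S^5,\m)_L$ and all principal curvatures exceed $\delta$.

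\begin{lemma}\label{lem:neck}
Let $\m_s$, $s\in[0,1]$, be a path of $T$-invariant metrics on $S^5$ of constant volume with $\Ric>4\delta^2$. Then a bundle of type $(\m_0,\delta)$ also has a metric of type $(\m_1,\delta/2)$.
\end{lemma}
\begin{proof}
By Moser's argument, after an equivariant isotopy the volume form is independent of $s$. Make the path constant near its ends. For large $\Lambda$ put $\beta=1/(2\Lambda)$, and consider
\[dt^2+\varphi(t)^2\,\m_{(\log t)/\Lambda},\qquad\varphi=\delta t^{1-\beta},\qquad 1\leq t\leq e^\Lambda.\]
Then $\delta/2<\varphi'<\delta$. The shape operator of the slices is $\varphi'/\varphi$ plus a trace-free term of size $O(1/(\Lambda t))$. Hence
\[t^2\Ric(\partial_t,\partial_t)=5\beta(1-\beta)-O(\Lambda^{-2}).\]
The mixed entries of $t^2\Ric$ are $O(\Lambda^{-1})$. In tangential directions $t^2\Ric$ has a positive lower bound independent of $\Lambda$, because $\Ric(\m_s)>4\delta^2$. So $\Ric>0$ for large $\Lambda$. Glue this collar to the given bundle and rescale.
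\end{proof}

Put $\rho=|x|$, and let $\theta$ be the standard connection form of the Hopf map, of period $2\pi$. The Taub--NUT metric on $\C^2$ is
\[\g_{TN}=V|dx|^2+\eps^2V^{-1}\theta^2,\qquad V=1+\frac{\eps}{2\rho}.\]
It is smooth, $U(2)$-invariant and Ricci flat \cite{GH}, and changing $\eps$ amounts to rescaling. If $r\geq\rho$ is the distance from the origin, then $\g_{TN}=dr^2+h^2\g_{S^2}+f^2\theta^2$ with $h=\rho V^{1/2}$ and $f=\eps V^{-1/2}$. One computes
\[h'=1-\frac f{4h},\qquad f'=\frac{f^2}{4h^2},\qquad\frac fh=\frac{2\eps}{2\rho+\eps}.\]
So $h$ is convex and $r/2\leq h\leq r$. The distance spheres are Berger spheres with positive Ricci curvature $\Ric^{S}$. Their shape operator $\mathcal S$ has eigenvalues $h'/h$, $h'/h$, $f'/f$, and therefore
\begin{equation}\label{eq:shape}
r\tr\mathcal S\geq2,\qquad 2r\mathcal S\geq\frac{\eps}{2\rho+\eps}.
\end{equation}
Let $\m_\eps$ be the metric induced on the sphere $\{|z|^2+r^2=1\}\subset\C\times(\C^2,\g_{TN})$.

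\begin{lemma}\label{lem:sphere}
The metrics $\m_\eps$ are $T$-invariant and extend smoothly in $1/\eps$ to the round metric $\m_\infty$. They satisfy $\Ric\geq\frac13\min(\eps,1)$, and their volume is comparable to $\min(\eps,1)$.
\end{lemma}
\begin{proof}
The first claim is clear in normal coordinates for $\g_{TN}$. Write $r=\sin s$ and $z=e^{i\alpha}\cos s$. Then
\[\m_\eps=ds^2+\cos^2s\,d\alpha^2+h(r)^2\g_{S^2}+f(r)^2\theta^2.\]
Ricci flatness of $\g_{TN}$ means $\tr(\mathcal S'+\mathcal S^2)=0$ and $\Ric^S=\mathcal S'+(\tr\mathcal S)\mathcal S$. It follows that the Ricci tensor of $\m_\eps$, which is diagonal, equals $1+r\tr\mathcal S$ in the directions $s$ and $\alpha$, and $r^2\Ric^S+2r\mathcal S$ along the Berger spheres. Now apply \eqref{eq:shape}.

The volume is a constant multiple of $\int_0^1h^2f\,dr$, and here $r\eps/(2+\eps)\leq f\leq\min(\eps,2)$.
\end{proof}

\subsection{Metrics on a block}

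By the last two lemmas, we can reach the boundary metric $\m_\eps$ with any principal curvature that is small compared with $\sqrt\eps$. We therefore fix
\[\mu=\eps^{11/20},\qquad\text{so that}\qquad \eps^{3/5}|\log\eps|\ll\mu\ll\eps^{1/2}.\]

\begin{prop}\label{prop:block}
For every block $E$ there is a $K>0$ such that, for all small $\eps$, $E$ has a metric with $\Ric>0$ and the following boundary. Each of its two components is, after rescaling, the bundle with fibre $(S^5,\m_\eps)$. Its principal curvatures are then $-9K\mu$ at the input and $K\mu$ at the output.
\end{prop}
\begin{proof}
The constants $c,C,C'>0$ below may depend on the block but not on $\eps$.

\emph{Step 1: inserting Taub--NUT metrics.} Let $\g_A$ be the product of $dt^2$ and the round metric. Choose a tubular neighbourhood of $\Sigma$, modelled on the orthogonal normal bundle and with derivative the identity along $\Sigma$. Choose also a unitary connection on $N$. Near $\Sigma$ we then have the function $\rho=|x|$, the tensor $|Dx|^2$ formed with the covariant differential, and a connection form $\theta$. Extend them over $A_L\setminus\Sigma$ to a positive function, a non-negative symmetric tensor and a connection. For $|t|\geq1$ we make the standard choices. Define
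\[\g_0=\g_A+(V-1)|Dx|^2+\eps^2V^{-1}\theta^2 .\]
Near $\Sigma$ this is the sum of $\g_{TN}$ on the fibres of $N$ and the pullback of the smooth tensor $\g_A-|Dx|^2$. Along $\Sigma$ the latter is the induced metric $\g_\Sigma$. So $\g_0$ is a smooth metric on $E$.

Put $\sigma=\rho+\eps$. We claim that
\begin{equation}\label{eq:g0}
\Ric(\g_0)\geq-C\eps\sigma^{-2}.
\end{equation}
Away from $\Sigma$, the metric is locally an $O(\eps)$-perturbation of the product of $\g_A$ with a line. Near $\Sigma$ consider a point with $\rho=\rho_0$, and take coordinates $y$ on $\Sigma$ centred at its foot point.

Suppose $\rho_0\leq\eps$. Substitute $y=\eps Y$ and $q=\sqrt\eps\,Q$. Then $\eps^{-2}\g_0$ depends smoothly on $\eps\geq0$. At $\eps=0$ it is the product of $\R^2$ with a Taub--NUT metric. So its Ricci tensor is $O(\eps)$.

Suppose $\rho_0\geq\eps$. Substitute $y=\rho_0Y$ and $x=\rho_0X$, unwrap the circle, and multiply its coordinate by $\eps/\rho_0$. Then $\rho_0^{-2}\g_0$ depends smoothly on the two parameters $\rho_0\geq0$ and $\eps/\rho_0\in[0,1]$. If the first vanishes, it is Ricci flat and $\rho_0^{-2}\g_A$ is flat. If the second vanishes, it is the product of $\rho_0^{-2}\g_A$ with a line. So in these coordinates $\Ric(\g_0)-\Ric(\g_A)$ is bounded by a constant times the product of the two parameters, which is $\eps$. Since $\Ric(\g_A)\geq0$, this proves \eqref{eq:g0}.

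We say that a tensor is $\mathcal O(\eta)$ if its $i$-th covariant derivative is $O(\eta\sigma^{-i})$ for $i\leq2$. The above charts show that a change of the metric by a small $\mathcal O(\eta)$ changes $\Ric$ by its linearisation, which is $O(\eta\sigma^{-2})$, and by a remainder $O(\eta^2\sigma^{-2})$. They also show that, on scale $\sigma$ near $\Sigma$, the metric $\g_0$ differs from $\g_{\R^2}+\g_{TN}$ by $\mathcal O(\sigma)$.

\emph{Step 2: adjusting the ends.} For $|t|\geq1$, $\g_0$ is the product of $dt^2$ and the metric induced on $\{|z|^2+\rho^2=1\}$. From $dr=V^{1/2}d\rho$ we see that $r^2-\rho^2$ is $O(\sigma\eps|\log\eps|)$, and that each derivative costs a factor $\sigma^{-1}$. Define $\zeta=\zeta(\rho)$ by
\[r(\zeta\rho)^2+\zeta^2(1-\rho^2)=1.\]
By the implicit function theorem, $\zeta-1$ obeys the same bounds. The map $(z,q)\mapsto(\zeta z,\sqrt\zeta\,q)$ identifies our sphere with $\{|z|^2+r^2=1\}$, and the two induced metrics differ by $\mathcal O(\eps|\log\eps|)$. Interpolate between them on $1\leq|t|\leq2$. We obtain a metric $\g_1$ which equals $dt^2+\m_\eps$ for $|t|\geq2$, and so has $\Ric\geq0$ there. Since $\sigma\geq\eps$, we have everywhere
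\begin{equation}\label{eq:g1}
\Ric(\g_1)\geq-C\eps|\log\eps|\,\sigma^{-2}\geq-o(\mu)\,\sigma^{-8/5}.
\end{equation}

\emph{Step 3: positivity near $\Sigma$.} Let $U=(\eps^2+r^2)^{1/5}$. Let $P$ be the tensor $U\cdot(\g_\Sigma+7\g_{TN})$, multiplied by a fixed cut-off function of $\rho$ which is supported in the tubular neighbourhood and equals $1$ near $\Sigma$.

On the product $\R^2\times(\C^2,\g_{TN})$, the derivative of $\Ric$ in the direction $-2P$ is
\[\Delta U\cdot\g_{\R^2}+16\Hess U+7\,\Delta U\cdot\g_{TN},\]
where $\Delta=\tr\Hess$. We have $U''\geq-\frac35U'/r$, and $\Delta U\geq U''+2U'/r\geq\frac75U'/r$ by \eqref{eq:shape}. So the radial eigenvalue is at least $23U''+14U'/r\geq\frac15U'/r$. The other eigenvalues are at least $\frac75U'/r$. Moreover, $U'/r$ is comparable to $\sigma^{-8/5}$. By the end of Step 1, the derivative at $\g_1$ is therefore at least $c\sigma^{-8/5}$ wherever $\sigma$ is below a fixed small constant. Elsewhere it is bounded.

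Let $\chi(t)\in[0,1]$ be a cut-off function with $\chi=1$ for $|t|\leq2$ and $\chi=0$ for $|t|\geq3$. Put
\[\g_2=\g_1-2\mu\chi^2P=\g_1+\mathcal O\big(\mu\sigma^{2/5}(\chi+\sigma)^2\big).\]
In the linearisation, the terms containing derivatives of $\chi$ are $O(\mu\chi\sigma^{-3/5}+\mu)$. The remainder is $O(\mu^2(\chi^2\sigma^{-8/5}+1))$. Using Young's inequality, and \eqref{eq:g1} on $|t|\leq2$, we get
\begin{equation}\label{eq:g2}
\Ric(\g_2)\geq\mu\,(c\chi^2\sigma^{-8/5}-C)
\end{equation}
on all of $E$.

\emph{Step 4: bending.} Take $K=2C$ with $C$ as in \eqref{eq:g2}, and let $\omega(t)$ satisfy $\omega'=K\mu(5-t)$. The formula for a conformal change gives
\[\Ric(e^{2\omega}\g_2)\geq\Ric(\g_2)+\big(K\mu|dt|^2-C'K\mu|\Hess t|-C'K^2\mu^2\big)\g_2 .\]
We check that the right side is positive for small $\eps$.

On $|t|\leq2$ we have $|\Hess t|\leq C'/\sigma$. So there is a $\sigma_1>0$, independent of $\eps$, such that the term $c\mu\sigma^{-8/5}$ dominates where $\sigma\leq\sigma_1$. Where $\sigma\geq\sigma_1$, we have $|dt|\to1$ and $\Hess t\to0$ uniformly as $\eps\to0$, and $K\mu$ dominates.

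On $|t|\geq2$ the metric $\g_1$ is a product. Hence $|dt|\to1$ and $|\Hess t|\leq C'\mu(\chi^2\sigma^{-8/5}+1)$, and \eqref{eq:g2} again gives positivity.

Near the boundary the metric is $e^{2\omega}(dt^2+\m_\eps)$, with $\omega'(-4)=9K\mu$ and $\omega'(4)=K\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metric}]
We show by induction that $(B\times D^6)\cup E_1\cup\dots\cup E_i$ has a metric of type $(\m_\infty,\delta_i)$ for some $\delta_i>0$. For $i=0$ take a spherical cap.

Let $K$ be the constant of $E_{i+1}$, and let $\eps$ be small. Rescale the metrics $\m_{\eps'}$, $\eps\leq\eps'\leq\infty$, to the volume of $\m_\eps$. By Lemma~\ref{lem:sphere} the scale factors are bounded above, so the rescaled metrics have $\Ric\geq c\eps>4(18K\mu)^2$. The round metric is scaled down, which increases principal curvatures, and $\delta_i>18K\mu$. So Lemma~\ref{lem:neck} gives a metric of type $(\m_\eps,9K\mu)$.

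Glue on $E_{i+1}$ with the metric of Proposition~\ref{prop:block}. Then use Lemma~\ref{lem:neck} with a small $\delta$ and the reversed path to return to a round boundary. This completes the induction. At the end, glue on a bundle of round hemispheres.
\end{proof}

\section{Modular symbols and the $\hat A$-class}\label{sec:symbols}

Fix $j\geq2$ and put $n=2j-3$. Let $\mathcal F$ be the space of homogeneous elements of degree $n$ in $(xyz)^{-1}\C[x^2,y^2,z^2]$. They are odd in each variable. This section is devoted to the following theorem.

\begin{theorem}\label{thm:equation}
Let $F,G\in\mathcal F$, with $F$ symmetric and $G(x,y;z)$ symmetric in $x,y$. Suppose that
\begin{equation}\label{eq:R1}
F(x,y,z)=G(x,y+z;y)+G(x,y+z;z).
\end{equation}
Then $xyzF$ is a multiple of $\Ahat_j$.
\end{theorem}

The parts of degree $n$ of
\[F=\frac1{\sinh x\sinh y\sinh z},\qquad G=\frac{\coth z}{\sinh x\sinh y}\]
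give a solution with $xyzF=4^j\Ahat_j$. So we must show that the possible $F$ span a space of dimension at most one.

\subsection{From solutions to symbols}

\begin{lemma}\label{lem:H}
For each solution $(F,G)$ there are a function $H(s;x,y)\in\mathcal F$, symmetric in $x,y$, and a number $\beta$, both linear in $(F,G)$, such that
\begin{align}
G(y,z;x)&=H(y+z;y,x)+H(y+z;z,x),\label{eq:R2}\\
H(s;y,z)&=H(s;y+z,z)+H(s;y,y+z)+\beta s^n.\label{eq:R3}
\end{align}
\end{lemma}
\begin{proof}
Write $\nabla_y\phi=\phi(y)-\phi(y-s)$. A rational function killed by $\nabla_y$ does not depend on $y$. In particular, $\nabla_y$ is injective on odd functions. Equation \eqref{eq:R2} says
\[\nabla_yH(s;y,x)=G(y,s-y;x).\]
The right side is a multiple of $\frac1y+\frac1{s-y}=\nabla_y\frac1y$, plus $x^{-1}p(y-s/2)$ for an even polynomial $p$ with coefficients in $\C[s,x]$. The second term is $\nabla_y$ of the odd primitive of $(sx)^{-1}S_s^{-1}p$. This gives a unique solution $H$ which is odd in $y$, and $sxyH$ is a polynomial. It is odd in $x$, and then odd in $s$ by homogeneity. So $H\in\mathcal F$.

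By \eqref{eq:R1},
\begin{align*}
\nabla_x\nabla_yH&=G(y,s-y;x)+G(y,s-y;s-x)\\
&=F(s-y,x,y-x)+F(s-x,y,x-y).
\end{align*}
This is symmetric in $x,y$, and hence so is $H$.

Finally, apply $\nabla_y$ to $H(s;y,z)-H(s;y+z,z)-H(s;y,y+z)$. The result is
\begin{align*}
&\big(G(y,s-y;z)-G(y,s-y;y+z)\big)\\
&\qquad-\big(G(y+z,s-y-z;z)+G(y+z,s-y-z;y-s)\big).
\end{align*}
By \eqref{eq:R1} both brackets equal $F(s-y,y+z,z)$. So the expression is independent of $y$, and by symmetry of $z$. It is therefore a multiple of $s^n$.
\end{proof}

It now suffices to prove that $\beta=0$ implies $F=0$.

Let $M$ be a lattice of rank at most three, whose elements we treat as linear polynomials. By a \emph{symbol} we mean a function which assigns to each basis $m_1,\dots,m_r$ of $M$ a homogeneous element
\[\Phi[m_1,\dots,m_r]\in(m_1\cdots m_r)^{-1}\Sym(M\otimes\C)\]
of fixed degree. We require that it is symmetric, changes sign when a basis vector does, and satisfies
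\[\Phi[y,z,\dots]=\Phi[y+z,z,\dots]+\Phi[y,y+z,\dots].\]
After multiplication by the sign of the determinant, these are the relations in Bykovski\u\i's presentation of the Steinberg module $\St(M\otimes\Q)$, the top reduced homology of the Tits building \cite{Byk}, \cite[Theorem B]{CP}. So a symbol is a homomorphism on this module. It thus extends to all bases of $M\otimes\Q$, and is unchanged by positive rescaling of their vectors.

For primitive $m\in M$, the \emph{residue}
\[(\Res_m\Phi)[\bar m_2,\dots]=\big(m\,\Phi[m,m_2,\dots]\big)\big|_{m=0}\]
is a symbol on $M/\Z m$. The three-term relation shows that it does not depend on the lifts $m_i$. Passing to the link of the vertex $\Q m$ of the building defines a map of Steinberg modules, which kills the apartments not containing this vertex. Its composition with $\Res_m\Phi$ equals $(m\Phi)|_{m=0}$ on integral bases, hence always. Consequently, the value of $\Phi$ on any rational basis has poles only along its own vectors, and $GL(M\otimes\Q)$ acts on the space of symbols.

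A symbol has \emph{level one} if it is invariant under $GL(M)$. It can then be transported to a symbol $\Phi_\Lambda$ for any lattice $\Lambda$ of the same rank. It has \emph{level two} if it is invariant under the stabiliser of a given non-zero class $s\in M/2M$. Giving $s$ is the same as giving the lattice $M+\Z\frac s2$. So a symbol of level two yields a symbol $\Phi_{\Lambda\subset\Lambda'}$ for each inclusion of index two. The Hecke operator $T_p$ is the sum of the transported symbols over all sublattices of prime index $p$. At level two we take $p$ odd, so that $s$ determines a class in each sublattice.

Suppose that $\beta=0$. On a lattice of rank three define $\Phi[x,y,z]$ to be
\[F(x,y,z),\qquad G(x,y;z),\qquad H(x;y,z)\]
if $s\equiv x+y+z$, $s\equiv x+y$, $s\equiv x$, respectively. The three-term relations are then exactly \eqref{eq:R1}, \eqref{eq:R2} and \eqref{eq:R3}. So $\Phi$ is a symbol of level two.

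\subsection{Vanishing of the residues}

We first recall the symbols of rank two and degree $2j-2$. By the Eichler--Shimura--Manin theory \cite{Manin,PP}, the polynomial symbols of level one and two correspond Hecke-equivariantly to the cusp forms of weight $2j$ for $SL_2(\Z)$ and $\Gamma_0(2)$. The value $\phi[x,y]$, with $s\equiv x$ at level two, is the odd part of the period polynomial. Boundary symbols are even and do not occur. Denote by $\pi(\phi)$ the coefficient of $x^ny$ in this value.

For a newform $f$ of level one or two, $\pi(\phi)$ is a non-zero multiple of $L(f,2)$ or $L(f,2j-2)$. These two values are related by the functional equation. Since $2j\geq8$, the second is given by a convergent Euler product. Hence $\pi(\phi)\neq0$.

At level one the polynomial symbols have codimension one. A complement is spanned by the part $\mathcal E$ of degree $2j-2$ of $\coth x\coth y$, and $\pi(\mathcal E)\neq0$. The value of $\mathcal E$ on any rational basis is the corresponding part of $4\sum e^{-2m}$. Here $m$ runs over the lattice points of the cone spanned by the basis, and boundary points have weight $\frac12$; compare \cite{Solomon}. A lattice point lies in exactly one sublattice of index $p$, unless it is divisible by $p$, when it lies in all $p+1$. So $T_p\mathcal E=(1+p^{2j-1})\mathcal E$. By multiplicity one, $\pi$ is thus non-zero on every Hecke eigenvector of level one.

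\begin{prop}\label{prop:res}
Every symbol of rank three, degree $n$ and level one or two is polynomial.
\end{prop}
\begin{proof}
Let $\phi=\Res_m\Phi$, where $m\not\equiv s$ at level two. It has the same level as $\Phi$, and up to transport it does not depend on $m$. We start with two observations.

First, $\pi(\phi)=0$. To see this, take a basis $x,y,z$, with $s\equiv x$ at level two. By invariance, $\Phi[x,y,z]$ lies in $\mathcal F$ and is symmetric in $y,z$. So its coefficient of $x^n$ is $\pi(\phi)(y/z+z/y)$. The three-term relation in $y,z$ then gives $3\pi(\phi)=0$.

Second, $\Res_m(T_p\Phi)=(T_p+p)\phi$. Indeed, the $p+1$ sublattices containing $m$ contribute $T_p\phi$. In each of the other $p^2$ sublattices the vector $pm$ is primitive, with quotient $M/\Z m$, so each contributes $\phi/p$. Hence the space of all residues $\phi$, if non-zero, contains a Hecke eigenvector.

At level one these observations prove the claim. Now let $\Phi$ have level two. Let $\psi$ be its residue along a primitive vector congruent to $s$. It is a symbol of level one. The two sums
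\[\sum_{M'\supset M}\Phi_{M\subset M'}\qquad\text{and}\qquad\sum_{M'\subset M}\Phi_{M'\subset M},\]
each with seven terms, have level one. So their residues along a primitive $m\in M$ vanish. With $\Lambda=M/\Z m$ this reads
\begin{equation}\label{eq:traces}
2\sum_{\Lambda'\supset\Lambda}\phi_{\Lambda\subset\Lambda'}+\psi_\Lambda=0,\qquad
\sum_{\Lambda'\subset\Lambda}\phi_{\Lambda'\subset\Lambda}+2\psi_\Lambda=0.
\end{equation}
In the first sum, the six classes $s\not\equiv m$ map two-to-one onto the non-zero classes of $\Lambda/2\Lambda$. In the second, three sublattices contain $m$. In each of the other four, $2m$ is primitive and represents $s$, giving $\psi_\Lambda/2$.

For a basis $x,y$ of $\Lambda$, write $(\Res_y\phi)[x]=e_0x^{2j-1}$ if $y\not\equiv s$, and $e_1x^{2j-1}$ if $y\equiv s$. Iterated residues commute, so the constant for $\psi$ is $e_1$. Taking residues in \eqref{eq:traces} in the same way, we get
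\[4e_0+3e_1=0,\qquad 2^{2j-1}e_0+3e_1=0.\]
Thus $e_0=e_1=0$, and $\phi$ is polynomial.

Suppose that some residue $\phi$ is non-zero. We may take it to be a Hecke eigenvector. As $\pi(\phi)=0$, it does not come from a newform of level two. By Atkin--Lehner theory it then has the form
\[\phi_{\Lambda\subset\Lambda'}=\alpha P_\Lambda+\alpha'P_{\Lambda'},\]
where $P$ is the symbol of a cuspidal eigenform of level one. In particular $2j\geq12$. Let $T_2P=a_2P$.

For $s\equiv x$ the lattice $\Lambda'$ has the basis $x/2,y$. So $\pi(\phi)=0$ gives $\alpha'=-2^n\alpha$. The lattices containing $\Lambda$ with index two are the halves of its sublattices of index two, and $P_{\Lambda/2}=2^{-n-1}P_\Lambda$. Eliminating $\psi$ from \eqref{eq:traces} therefore gives
\[a_2\alpha+3\alpha'=4\,(3\alpha+2^{-n-1}a_2\alpha').\]
It follows that $a_2=4+2^{2j-3}$. This contradicts Deligne's bound $|a_2|\leq2^{j+1/2}$. Hence $\phi=0$, and then $\psi=0$ by \eqref{eq:traces}.
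\end{proof}

\subsection{Polynomial symbols}

\begin{prop}\label{prop:poly}
Let $\Phi$ be a polynomial symbol of rank three and degree $n\geq1$ which is invariant under a subgroup $\Gamma\subset SL(M)$ of finite index. Then, for each basis $x,y,z$, no monomial of $\Phi[x,y,z]$ is divisible by $xyz$.
\end{prop}
\begin{proof}
We may assume that $\Gamma$ is torsion-free. Let $\mathbb V=\Sym^n(M\otimes\C)$, and let $\mathcal T$ be the Tits building. It is the graph whose vertices are the lines and planes in $M\otimes\Q$ and whose edges are the flags. The equivariant cohomology $H^*_\Gamma(\mathcal T;\mathbb V)$ is the cohomology of the Borel--Serre boundary for $\Gamma$.

The representation $\mathbb V$ of $SL_3$ is not self-dual. So there are no non-zero square-integrable harmonic forms with values in $\mathbb V$, and the inner cohomology vanishes (\cite[II.6.12]{BW}, \cite{BC}; see also \cite{BHHM}). In other words,
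\begin{equation}\label{eq:inner}
H^*(\Gamma;\mathbb V)\longrightarrow H^*_\Gamma(\mathcal T;\mathbb V)\quad\text{is injective.}
\end{equation}

The symbol is an invariant element of $H^1(\mathcal T;\mathbb V)$. Represent it by a cochain $f$, and write $\gamma f-f=\delta\eta_\gamma$ with $\eta_\gamma\in C^0(\mathcal T;\mathbb V)$. The group coboundary of $\eta$ takes values in the constants $\mathbb V$. It is a $2$-cocycle whose class dies in $H^2_\Gamma(\mathcal T;\mathbb V)$. By \eqref{eq:inner} we may therefore assume that $\eta$ is a cocycle.

By Shapiro's lemma, the class of $\eta$ consists of classes in the groups $H^1(\Gamma\cap Q;\mathbb V)$, one for each orbit of vertices. Here $Q$ is the parabolic subgroup fixing the vertex. Let $U_Q$ be its unipotent radical. By Kostant's theorem, $H^1(\Gamma\cap U_Q;\mathbb V)$ is the irreducible representation of dimension $n+2$ of the subgroup $SL_2$ of the Levi factor; see \cite[Section 2.3]{BHHM}. It has no vectors fixed by $\Gamma\cap Q$. By the inflation-restriction sequence, each class in $H^1(\Gamma\cap Q;\mathbb V)$ comes from $\mathbb V^{U_Q}$. After changing $f$ by a coboundary, we may thus assume that at every vertex $\eta_\gamma$ takes its value in the corresponding $\mathbb V^{U_Q}$.

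For the line $\langle x\rangle$ this subspace is $\C x^n$. For the plane $\langle x,y\rangle$ it consists of the polynomials in $x,y$. Hence the value $f_0$ of $f$ on the flag $\langle x\rangle\subset\langle x,y\rangle$ is fixed modulo $\C[x,y]$ by the unipotent elements of $\Gamma$ preserving this flag. By Zariski density, $x\partial_zf_0$ and $x\partial_yf_0$ lie in $\C[x,y]$. So $f_0\in\C[x,y]+\C x^{n-1}z$, and no monomial of $f_0$ is divisible by $xyz$. Now $\Phi[x,y,z]$ is a signed sum of six such values, one for each ordering of the basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equation}]
If $\beta=0$, then $F$ is a value of a symbol of level two. It is a polynomial by Proposition~\ref{prop:res}. Being odd in each variable, it is divisible by $xyz$. So $F=0$ by Proposition~\ref{prop:poly}.
\end{proof}

\section{Rational cohomology of the moduli spaces}\label{sec:cohom}

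\subsection{The universal block}

Let $Y_g$ be a component of the space of connected oriented surfaces of genus $g$ in $A$ which equal $\Sigma_0$ for $|t|\geq\frac12$. Let $X_g=ET\times_TY_g$. A map $B\to X_g$ gives, after smoothing, a block over $B$. By naturality, the classes $d$, $\Delta_c$ and
\[y_i=\int_{\hat\Sigma}\tau^i\]
are defined on $X_g$.

The circle which acts on $q$ by scalars acts trivially on $Y_g$. So $H^*(X_g)=H^*(X_g')[u]$, where $X'_g$ is the Borel construction for the quotient torus. The subring $H^*(X'_g)$ consists of the classes which do not change when $L_2$ and $L_3$ are tensored with a common line bundle. It contains $a$, $b$, $d$ and all the classes $\int_{\hat\Sigma}\tau^i(\ell-u)^m$.

\begin{prop}\label{prop:univ}
In a range of degrees tending to infinity with $g$, the ring $H^*(X_g')$ is a polynomial algebra over $\Q[a,b]$. Its generators have even degree and can be chosen to include $d$, $y_2$ and $y_3$. They restrict to polynomial generators of $H^*(Y_g)$.
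\end{prop}
\begin{proof}
Let $Z$ be the Thom space of the orthogonal complement of the tautological bundle over the Grassmannian of oriented planes in $\R^5$. The manifold $A$ is simply connected and five-dimensional. By \cite[Section 1.3]{CRW}, the scanning map from $Y_g$ to a component $\mathcal Y$ of a section space is a homology isomorphism in degrees at most $(2g-2)/3$. The sections are those of the $Z$-bundle associated with $TA$, with fixed boundary values.

The reduced cohomology of $Z$ has the basis $\vartheta\tau^i$, $0\leq i\leq3$, where $\vartheta$ is the Thom class and $\tau$ the Euler class. Under scanning, $\vartheta\tau^i$ corresponds to the push-forward of $\tau^i$ from the surface to $A$. As all these degrees are odd, $Z$ is rationally $S^3\vee S^5\vee S^7\vee S^9$. By Hilton's theorem its rational homotopy lies in odd degrees.

The space $A$ arises from $\partial A\cup J$ by attaching one $5$-cell. So restriction to $J$ is a fibration of the section space over $\Omega Z$ with fibre $\Omega^5Z$. By parity, we get exact sequences
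\[0\to\pi_{m+5}(Z)\otimes\Q\to\pi_m(\mathcal Y)\otimes\Q\to\pi_{m+1}(Z)\otimes\Q\to0 ,\]
and these groups vanish for odd $m$. The space $\mathcal Y$ is nilpotent \cite{Moller}. So its cohomology is the polynomial algebra on the dual of its rational homotopy.

For $i=2,3$, the class $y_i$ is the integral of $\vartheta\tau^i$ over $A$. It is non-zero on the subgroup $\pi_{2i+3}(Z)\otimes\Q$. By Lemma~\ref{lem:block}, $\pm d$ is the integral of $\vartheta$ over $J$. It is pulled back from $\Omega Z$ and is non-zero on $\pi_3(Z)\otimes\Q$. Hence $d,y_2,y_3$ are independent modulo decomposables.

Finally, the Serre spectral sequence of the Borel construction collapses in our range, because only even degrees occur.
\end{proof}

Fix $k$, and choose $g>0$ so large that Proposition~\ref{prop:univ} holds up to degree $k+6$. If $\kappa_c$ has degree at most $k$, write $\Delta_c$ as a polynomial in the generators with coefficients in $\Q[a,b,u]$. Let $\varphi_0(c)$ be its constant term. Let $\varphi_2(c)$ and $\varphi_3(c)$ be the coefficients of the monomials $y_2$ and $y_3$.

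\begin{prop}\label{prop:detect}
Let $c$ be homogeneous with $6<\deg c\leq k+6$. If $\varphi_0(c)$, $\varphi_2(c)$ and $\varphi_3(c)$ vanish, then $c$ is a multiple of some $\Ahat_j$.
\end{prop}
\begin{proof}
For a polynomial $q(\tau,v^2,\ell)$, define $\lambda_0(q),\lambda_2(q),\lambda_3(q)$ by extracting the same three coefficients from $\int_{\hat\Sigma}q-\int_{\hat\Sigma_0}q$. By \eqref{eq:Delta} and \eqref{eq:loc} we have $\varphi_i(c)=\lambda_i(q_c)$. The values $\lambda_i(\tau^r(\ell-u)^m)$ lie in $\Q[a,b]$, and
\begin{equation}\label{eq:values}
\lambda_0(\tau)=-2g,\quad\lambda_2(1)=0,\quad\lambda_2(\tau^2)=1,\quad\lambda_3(\tau)=0,\quad\lambda_3(\tau^3)=1.
\end{equation}

Let $q$ be even in $\tau$ and of degree at most $k/2+1$ in $\ell$. Let $q^a(\ell)$ and $q^b(\ell)$ be its values at $(\tau^2,v^2)=(a^2,b^2)$ and $(b^2,a^2)$. Modulo \eqref{eq:whitney},
\[(a^2-b^2)\,q=(\tau^2-b^2)\,q^a(\ell)+(a^2-\tau^2)\,q^b(\ell).\]
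Let $\lambda$ be one of the functionals $q\mapsto\lambda_i(q)$ or $q\mapsto\lambda_i(\tau q)$. Taylor expansion at $\ell=u$ gives
\[\lambda(q)=D^aq^a(u)+D^bq^b(u).\]
Here $D^a$ and $D^b$ are polynomials in $\partial_u$ with coefficients in $\Q(a,b)$. Their constant terms are
\[\frac{\lambda(\tau^2-b^2)}{a^2-b^2}\qquad\text{and}\qquad\frac{\lambda(a^2-\tau^2)}{a^2-b^2}.\]
On polynomials of bounded degree such operators commute, and those with non-zero constant term are invertible.

Suppose first that $\deg c\equiv2\bmod4$. Then $c=ec'$ and $q_c=\tau q$, with $q=c'(\tau,\ell+v/2,\ell-v/2)$ even in $\tau$. The equations $\lambda_0(\tau q)=\lambda_3(\tau q)=0$ form a linear system for $q^a$ and $q^b$. By \eqref{eq:values}, its matrix of constant terms is invertible. So $q^a(u)=c'(a,u+b/2,u-b/2)$ vanishes, and $c=0$.

Now let $\deg c=4j$ and take $\lambda=\lambda_2$. Then $D^a$ is invertible by \eqref{eq:values}, and \eqref{eq:stokes} says that $D^aS_b+D^bS_a=0$. Therefore
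\[0=\lambda_2(q_c)=D^aS_b\big(S_b^{-1}q_c^a-S_a^{-1}q_c^b\big).\]
So the even polynomial $S_b^{-1}q_c^a$ is symmetric in $a,b$. Let $Q$ be its odd primitive, and put
\[F=\frac{c}{xyz},\qquad G(a,b;z)=\frac1{ab}\Big(\frac{c(a,b,0)}z-Q(z)\Big).\]
Both lie in $\mathcal F$, and $G$ is symmetric in $a,b$. For $y=b/2+\ell$ and $z=b/2-\ell$ we have
\[c(a,y,z)=c(a,b,0)-yz\,q_c^a(\ell),\qquad Q(y)+Q(z)=b\,q_c^a(\ell).\]
These identities give $F(a,y,z)=G(a,b;y)+G(a,b;z)$, which is \eqref{eq:R1}. Theorem~\ref{thm:equation} completes the proof.
\end{proof}

\begin{remark}
In low degrees the symmetry of $S_b^{-1}q_c^a$ can be examined by hand. For $c=\alpha p_1^2+\beta p_2$ it says $4\alpha+7\beta=0$. For $c=\alpha p_1^3+\beta p_1p_2+\gamma e^2$ it says $44\alpha+31\beta=0$ and $8\alpha+6\beta+\gamma=0$. The solutions are the familiar polynomials $7p_1^2-4p_2$ and $31p_1^3-44p_1p_2+16p_3$.
\end{remark}

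\subsection{The observer moduli space}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal V=H^{>6}(BSO(6))$. Let $R=\Sym(\mathcal V)[w_1,w_2,w_3]$, where we write $\kappa_c$ for $c\in\mathcal V$ and give it degree $\deg c-6$, and where $\deg w_i=2$. A chain over $B$ defines a homomorphism $R\to H^*(B)$. It sends $\kappa_c$ to the tautological class of its bundle, and the $w_i$ to the Chern classes of its last output. Let $I$ be the intersection of the kernels for all chains. By Theorem~\ref{thm:metric} and Lemma~\ref{lem:lich}, $I$ contains the $\kappa_{\Ahat_j}$. We claim that they generate $I$.

Choose a graded complement $\mathcal V'\subset\mathcal V$ to the span of the $\Ahat_j$, and put $R'=\Sym(\mathcal V')[w_1,w_2,w_3]$. If the claim fails, there is a non-zero homogeneous $P\in I\cap R'$. Take one of minimal degree $k>0$, and choose $g$ as before Proposition~\ref{prop:detect}. From now on we work in degrees at most $k$.

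Identify $\Q[a,b,u]$ with $\Q[w_1,w_2,w_3]$, and let $\mathcal G$ be the polynomial algebra on the generators of Proposition~\ref{prop:univ}. Define $\Psi\colon R\to R\otimes\mathcal G$ by
\[\kappa_c\mapsto\kappa_c+\Delta_c,\qquad w_1\mapsto w_1,\qquad w_2\mapsto w_2+d,\qquad w_3\mapsto w_3+d.\]
Then $\Psi(I)\subset I\otimes\mathcal G$. Indeed, take a chain over $B$ with output $L$. By the Leray--Hirsch theorem, the bundle $(Y_g)_L$ over $B$ has cohomology $H^*(B)\otimes\mathcal G$. Each map from a closed manifold to $(Y_g)_L$ gives a chain with one more block, whose homomorphism is the pullback of $\Psi$. Such maps detect rational cohomology, and the inclusion follows.

Setting all generators of $\mathcal G$ equal to zero gives a unipotent automorphism $\Psi_0$ of $R$ which preserves $I$. So $\Psi_0^{-1}$ and the derivation $\log\Psi_0$ preserve $I$. If $\Psi_\eta$ is the coefficient of a generator $\eta$ in $\Psi$, then $\Psi_0^{-1}\Psi_\eta$ is also a derivation which preserves $I$.

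Call a homogeneous linear map $\varphi\colon\mathcal V\to\Q[w_1,w_2,w_3]$ \emph{admissible} if the derivation $\kappa_c\mapsto\varphi(c)$, $w_i\mapsto0$ does not raise degrees and preserves $I$. We have just shown that $\varphi_0,\varphi_2,\varphi_3$ are admissible. For $\eta=d$ we obtain a derivation which acts on $\Q[w_1,w_2,w_3]$ as $\partial_2+\partial_3$ and maps each $\kappa_c$ into this subring. Taking commutators with it, we see that $(\partial_2+\partial_3)\varphi$ is admissible whenever $\varphi$ is. The other two types of blocks give the same for $\partial_1+\partial_3$ and $\partial_1+\partial_2$. So all partial derivatives of admissible maps are admissible.

Suppose that $P$ involves some $\kappa_c$. Let $\mathcal V'_m$ be the homogeneous part of $\mathcal V'$ of largest degree which occurs in $P$. Let $0\neq c\in\mathcal V'_m$. By Proposition~\ref{prop:detect}, some iterated derivative $\varphi$ of one of the $\varphi_i$ sends $c$ to a non-zero constant. This $\varphi$ is scalar-valued on $\mathcal V'_m$ and zero in lower degrees. Its derivation lowers degrees and preserves $I\cap R'$, so it kills $P$ by minimality. The functionals obtained in this way span the dual of $\mathcal V'_m$. Hence $P$ does not involve $\mathcal V'_m$, a contradiction.

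Thus $P\in\Q[w_1,w_2,w_3]$. By minimality it is killed by the three operators $\partial_i+\partial_j$, so it is constant. This contradiction proves the claim.

Now let $k$ be arbitrary. As $R$ is finite-dimensional in degrees at most $k$, finitely many chains over connected bases suffice to cut out $I$ in these degrees. Let $g_0$ be at least $2k+3$ and at least their genera. Putting a constant block at the beginning of a chain does not change its homomorphism. So for any $g\geq g_0$ we may assume that all these chains have genus $g$. By Theorem~\ref{thm:metric}, their classifying maps factor through $\M^o_{\Ric>0}(W_g)$. By \eqref{eq:GRW}, a class of degree at most $k$ which vanishes on this space therefore lies in the ideal generated by the $\kappa_{\Ahat_j}$. Conversely, this ideal vanishes on $\M^o_{\scal\geq0}(W_g)$ by Lemma~\ref{lem:lich}. The other two spaces lie in between.
\end{proof}

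Corollary~\ref{cor:dual} follows because the image in homology is the annihilator of the kernel in cohomology.

\subsection{The full moduli space}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Diffeomorphisms of $M$ preserve $H^3(W_g;\Z)\subset H^3(M;\Z)$, and they preserve its symplectic form up to sign. For $m=3$ and $g\geq2$, this holds because the subgroup consists of those $x$ for which the form $(y,z)\mapsto xyz$ has rank at most two. Let $\mathcal P$ be the space of inner products on $\R^{2g}$. The $L^2$ inner product of harmonic forms defines a continuous map
\[\M(M)\longrightarrow\mathcal P/\Gamma_g .\]
The space $\mathcal P$ is convex and the action is proper, so $H^*(\mathcal P/\Gamma_g)=H^*(\Gamma_g)$.

By Borel \cite{Borel}, $H^*(Sp_{2g}(\Z))$ is stably the polynomial algebra on the odd components $x_i\in H^{4i-2}$ of the Chern character of the standard representation, equipped with a compatible complex structure. Reversing the symplectic form changes the sign of each $x_i$. So $H^*(\Gamma_g)$ is stably spanned by the monomials with an even number of factors. In degree $4i$ these correspond to the partitions of $2i$ into odd parts.

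By the family signature theorem \cite{Atiyah}, on a $W_g$-bundle the class $x_i$ is a fixed non-zero multiple of $\kappa_{\mathcal L_{i+1}}$, where $\mathcal L_j$ denotes the Hirzebruch class. For $j\geq2$ the classes $\mathcal L_j$ and $\Ahat_j$ are not proportional: their coefficients of $x^{2j}$ have opposite signs, while those of $x^{2j-2}y^2$ have equal signs. So the $\kappa_{\mathcal L_j}$ are algebraically independent modulo the $\kappa_{\Ahat_j}$.

By Theorem~\ref{thm:main}, the composition
\[\M^o_{\Ric>0}(W_g)\to\M_{\Ric>0}(M)\to\M_{\Ric\geq0}(M)\to\mathcal P/\Gamma_g\]
is therefore injective on cohomology in degrees at most $k$ for large $g$. If $M=W_g\times S^m$, the first map takes the product with the round metric.
\end{proof}

\end{document}
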